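\documentclass[12pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\sech}{\operatorname{sech}}

\title{Uniform decay of solutions in defocusing KdV type equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every $H^1$ solution of the defocusing generalized Korteweg-de Vries equation with nonlinearity $|u|^{p-1}u$, $p\geq 2$, converges to zero in $L^\infty(\R)$ as time goes to infinity. No smallness, spatial decay or complete integrability is required. The result covers the $L^2$ subcritical and long range powers, as well as sums of powers. We also show that mass and energy have limiting distributions in the variable $x/t$, which obey the group velocity law of the Airy equation. The proof uses a virial functional whose scale first shrinks and then expands in time.
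\end{abstract}

\maketitle

\section{Introduction and main results}

We study the long time behavior of real-valued solutions of the defocusing generalized Korteweg-de Vries equation (gKdV)
\begin{equation}\label{gKdV}
\partial_t u+\partial_x\big(\partial_x^2u-f(u)\big)=0,\qquad (t,x)\in\R\times\R .
\end{equation}
Throughout, $f\in C^1(\R)$, $f'$ is locally Lipschitz, and $f(0)=f'(0)=0$. We set $F(s):=\int_0^s f$ and assume that, for all $s\in\R$,
\begin{equation}\label{H}
sf(s)\geq 3F(s)\geq 0,\qquad s^2f'(s)\geq 2\big(sf(s)-F(s)\big).
\end{equation}
These conditions are stable under sums with positive coefficients. The main examples are
\begin{enumerate}
\item the powers $f(s)=|s|^{p-1}s$ with $p\geq 2$, which are $L^2$ subcritical for $p<5$;
\item in particular $f(s)=s^3$, the integrable defocusing modified KdV equation (mKdV);
\item perturbations of mKdV such as $f(s)=s^3+s^5$ or $f(s)=\sinh s-s$.
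\end{enumerate}

\medskip

The flow conserves the mass and the energy,
\begin{equation}\label{CL}
M(u):=\int u^2\,dx,\qquad E(u):=\int\Big(\frac12u_x^2+F(u)\Big)dx .
\end{equation}
By the theory of Kenig, Ponce and Vega \cite{KPV1,KPV2}, each $u_0\in H^1(\R)$ generates a global solution, bounded in $H^1$. This is the solution we refer to below; see Proposition \ref{Cauchy}.

\medskip

Equation \eqref{gKdV} has no solitons in $H^1$. The soliton resolution conjecture therefore predicts that every finite energy solution ends up as radiation, and in particular that its amplitude tends to zero. For $p<5$ and large data this has remained open. Our first result settles it for all $p\geq2$.

\begin{thm}[Uniform decay]\label{TH1}
Assume \eqref{H}, and let $u$ be the solution of \eqref{gKdV} with data $u_0\in H^1(\R)$. Then
\begin{equation}\label{decay}
\lim_{t\to\pm\infty}\|u(t)\|_{L^\infty(\R)}=0 .
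\end{equation}
Moreover, for any $N,L>0$,
\begin{equation}\label{locH1}
\lim_{t\to\pm\infty}\ \sup_{|y|\leq N|t|}\|u(t)\|_{H^1(y-L,\,y+L)}=0 .
\end{equation}
\end{thm}

\begin{rem}
It follows that $\|u(t)\|_{L^q}\to0$ for $2<q\leq\infty$, and that the potential energy tends to zero. By Duhamel's formula, $\|u(t+s)-e^{-s\partial_x^3}u(t)\|_{L^2}\to0$ uniformly for bounded $s$. No rate in \eqref{decay} can depend only on $M$ and $E$, as one sees by translating a solution in time.
\end{rem}

\begin{rem}[Small data]
The proof uses \eqref{H} only on the range of $u$. Hence Theorem \ref{TH1} holds for all small $H^1$ data when $f\in C^4$ and $f(s)=as^3+O(s^4)$ with $a>0$. For $a<0$ it fails, because there are arbitrarily small solitons.
\end{rem}

\medskip

Let us place Theorem \ref{TH1} among earlier results. The closest one is due to Tao \cite{Tao}. He showed that for defocusing powers the center of energy moves to the left faster than the center of mass. Thus a solution cannot remain strongly localized at a fixed scale for long times; see also Kwon and Shao \cite{KS}. This does not prevent a part of the solution from concentrating again and again.

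Combining Tao's formula with concentration compactness, Dodson \cite{Do} proved large data scattering for $p=5$, building on \cite{KKSV}. Farah, Linares, Pastor and Visciglia \cite{FLPV} did so for odd integers $p\geq7$. Supercritical equations with nonlocal dispersion were treated by Kim and Kwon \cite{KK} and by Campos, Linares and Santos \cite{CLS}. These arguments need the conserved quantities to control a scale invariant norm, which is false for $p<5$.

In the subcritical range, the decay theorems known to us require either small and localized data (see \cite{HN,GPR,Se} and references therein), or complete integrability together with weighted data \cite{DZ,CL}. To our knowledge \eqref{decay} is new for $H^1$ data even for mKdV.

The analogue of \eqref{decay} for the defocusing Schr\"odinger equation was obtained by Visciglia \cite{Vi} from the interaction Morawetz estimate. For the one dimensional wave equation it is due to Wei and Yang \cite{WY}, after an averaged version by Lindblad and Tao \cite{LT}.

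\medskip

Our second result describes where the radiation goes. Recall that Airy waves of frequency $\xi$ travel with velocity $-3\xi^2$.

\begin{thm}[Asymptotic velocities]\label{TH2}
Under the hypotheses of Theorem \ref{TH1}, there is a nonnegative measure $\mu$ on $(-\infty,0]$, with total mass $M(u_0)$ and $\int|z|\,d\mu\leq 6E(u_0)$, such that for all $\psi\in C_c(\R)$
\begin{equation}\label{vel}
\lim_{t\to+\infty}\int\psi\Big(\frac xt\Big)u^2\,dx=\int\psi\,d\mu,\qquad
\lim_{t\to+\infty}\int\psi\Big(\frac xt\Big)\,3u_x^2\,dx=\int|z|\,\psi(z)\,d\mu(z).
\end{equation}
In addition, for any $N>0$,
\begin{equation}\label{prop}
\int_1^\infty\!\!\int_{|x|\leq Nt}\Big[\Big(3u_{xx}-\frac xt\,u\Big)^2+f(u)^2\Big]dx\,\frac{dt}{t}<+\infty .
\end{equation}
\end{thm}

When the nonlinearity is supercritical at the origin, uniform decay yields scattering in a few lines.

\begin{thm}[Supercritical case]\label{TH3}
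Assume \eqref{H} and $f'(s)=o(s^4)$ as $s\to0$. Then for every $u_0\in H^1(\R)$ there are $u_\pm\in H^1(\R)$ such that $\|u(t)-e^{-t\partial_x^3}u_\pm\|_{H^1}\to0$ as $t\to\pm\infty$.
\end{thm}

\begin{rem}
For pure powers we do not claim that Theorem \ref{TH3} is new, see \cite{FLPV}. The proof given here needs neither homogeneity of $f$ nor a profile decomposition.
\end{rem}

\begin{rem}[What remains open]
Linear scattering cannot hold in the generality of Theorem \ref{TH1}, since mKdV already has logarithmic phase corrections \cite{DZ}. We do not prove scattering or modified scattering for $p<5$, and we do not treat $1<p<2$. We also do not know whether $\mu$ can have atoms, or whether $\int|z|\,d\mu=6E(u_0)$.
\end{rem}

\medskip

The method comes from Mu\~noz and Ponce \cite{MP}. They proved decay in the region $|x|\lesssim t^{1/2}/\log t$ for small solutions of quadratic KdV type equations that stay bounded in $L^1$. Their idea is to use virial functionals with weights such as $\tanh(x/\la(t))$, whose scale depends on time, and to absorb the term produced by $\la'$ into a flux with a sign. We adapt it in two ways.

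First, in \cite{MP} the sign comes from the flux of $u$ itself, which has no sign when $f$ is odd. We combine instead their weighted mass and energy, along an arbitrary line $x=vt$. The resulting flux has a sign for \emph{every} $v\in\R$. The algebra behind this fact is a local form of Tao's inequality, see Remark \ref{remTao}. Localized mass and energy along lines with $v>0$ are classical in the work of Martel and Merle \cite{MM}. The convex weights that we use to complete the square in $\la'$ go back to Graf \cite{Gr} and Nakanishi \cite{Na}.

Second, a scale that only grows gives a time integral such as \eqref{prop}, which cannot detect short episodes of concentration. Given a point $(t_n,x_n)$ with $t_n$ large, we let $\la$ decrease from the macroscopic size $t/R$ to the fixed size $R$ at time $t_n$, and then return to $t/R$. At the macroscopic scale the functional converges as $t\to+\infty$, so little flux is available in between. As a consequence, any limit profile near $(t_n,x_n)$ has finite total flux. A rigidity lemma shows that such a profile is zero.

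\medskip

Section \ref{S2} contains the proof of Theorem \ref{TH1}, in four steps. Theorems \ref{TH2} and \ref{TH3} are proved in Section \ref{S3}. By the symmetry $(t,x)\mapsto(-t,-x)$ we only consider $t\to+\infty$. Constants $C$ may depend on $f$, $M(u_0)$, $E(u_0)$ and the fixed weights.

\section{Proof of Theorem \ref{TH1}}\label{S2}

We use the densities and currents of \cite{Tao},
\[
\begin{aligned}
\rho&:=u^2, & j&:=3u_x^2+2\big(uf(u)-F(u)\big),\\
e&:=\tfrac12u_x^2+F(u), & k&:=\tfrac32u_{xx}^2+2f'(u)u_x^2+\tfrac12f(u)^2 .
\end{aligned}
\]
For $T\leq1$, let
\[
\|u\|_T:=\|u\|_{L^\infty_TH^1_x}+\|u_x\|_{L^4_TL^\infty_x}+\|u_{xx}\|_{L^\infty_xL^2_T}+\|u\|_{L^2_xL^\infty_T}.
\]
A \emph{weight} is a smooth function $\phi(t,x)$ such that, locally uniformly in $t$, $\phi$ and its derivatives are bounded and $\phi_x$ decays rapidly in $x$. The following result is standard. We recall why it holds for our class of $f$.

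\begin{prop}\label{Cauchy}
For $u_0\in H^1(\R)$ there is a unique solution $u\in C(\R:H^1(\R))$ of \eqref{gKdV} with $u(0)=u_0$ and $\|u(t_0+\cdot)\|_1<\infty$ for all $t_0$. It conserves $M$ and $E$, and $f(u)\in L^2_{\rm loc}(\R:H^2(\R))$. For every weight $\phi$,
\begin{align}
\frac d{dt}\int\phi\,\rho&=\int(\phi_t+\phi_{xxx})\,\rho-\int\phi_x\,j,\label{mass}\\
\frac d{dt}\int\phi\,e&=\int(\phi_t+\phi_{xxx})\,e-\int\phi_x\,k .\label{energy}
\end{align}
Identity \eqref{mass} holds for any distributional solution that is bounded in $H^1$.
\end{prop}

\begin{proof}
The Strichartz, smoothing and maximal function estimates of \cite{KPV1} give
\[
\|u\|_T\lesssim\|u(0)\|_{H^1}+\|(\partial_t+\partial_x^3)u\|_{L^1_TH^1_x}.
\]
On bounded sets $|f'(s)|\lesssim|s|$ and $|f''|\lesssim1$. Together with $\|uu_{xx}\|_{L^2_{T,x}}\leq\|u\|_T^2$, this gives $\|f(u)_x\|_{L^2_TH^1_x}\leq C(\|u\|_{L^\infty})\|u\|_T^2$. Hence the solutions with regularized $u_0$ and $f$ are uniformly bounded in $\|\cdot\|_T$, for a time $T$ depending only on $\|u_0\|_{H^1}$. Since $u_x\in L^1_TL^\infty_x$, the $L^2$ energy estimate for differences gives their convergence, and also uniqueness. Continuity in $H^1$ follows from Duhamel's formula.

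Mollifying in $x$ and passing to the limit gives \eqref{mass}, using only the $H^1$ bound. With the bounds above, the same procedure gives
\[
\begin{aligned}
\frac d{dt}\,\frac12\int\phi u_x^2&=\frac12\int(\phi_t+\phi_{xxx})u_x^2-\frac32\int\phi_xu_{xx}^2-\int(\phi u_x)_x\,f(u)_x,\\
\frac d{dt}\int\phi F(u)&=\int\phi_tF(u)+\int(\phi f(u))_x\,u_{xx}-\frac12\int\phi_xf(u)^2 .
\end{aligned}
\]
Their sum is \eqref{energy}, because $f(u)u_{xx}=F(u)_{xx}-f'(u)u_x^2$. Taking $\phi=1$ we obtain the conservation laws. As $F\geq0$, the solution is global and bounded in $H^1$.
\end{proof}

Apply \eqref{mass} with $\phi=1-\chi(x/L)$, where from now on $\chi\in C_c^\infty(-2,2)$, $0\leq\chi\leq1$, and $\chi=1$ on $[-1,1]$. Since $\int j\leq C$, we get
\begin{equation}\label{tail}
\int_{|x|\geq2L}u^2(t,x)\,dx\leq\int_{|x|\geq L}u_0^2\,dx+\frac{Ct}{L},\qquad t\geq0,\ L\geq1 .
\end{equation}

\medskip
\noindent
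\underline{Step 1:} A virial identity for all velocities.
\medskip

Let $\Psi$ be a smooth function with $\Psi''$ in the Schwartz class. Then $\Psi'$ and $\Psi-z\Psi'$ are bounded. Fix $v\in\R$, and let $\la(t)>0$ be affine on a time interval, with slope $b$ and $|b|\leq1$. We write
\[
z:=\frac{x-vt}{\la(t)},\qquad \si:=v+bz ,
\]
so that $\si$ is the velocity of the level lines of $z$. Define
\begin{equation}\label{VM}
\cV_{v,\la}(t):=\int\Psi'(z)\,(6e+v\rho)\,dx,\qquad
\cM_{v,\la}(t):=\cV_{v,\la}(t)-b\int\big(\Psi-z\Psi'\big)(z)\,\rho\,dx .
\end{equation}
Both functionals are bounded in time, and
\begin{equation}\label{close}
|\cM_{v,\la}(t)-\cV_{v,\la}(t)|\leq C|b| .
\end{equation}

\begin{lem}\label{virial}
If $\Psi''\geq0$, then
\begin{equation}\label{mono}
\frac d{dt}\cM_{v,\la}(t)\leq-\frac1{20\,\la(t)}\int\Psi''(z)\Big[(3u_{xx}-\si u)^2+f(u)^2\Big]dx+\frac{C(1+|v|)}{\la^3(t)} .
\end{equation}
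\end{lem}

\begin{proof}
We have $\cM_{v,\la}=\int6\Psi'(z)e+\theta(z)\rho$, where $\theta:=\si\Psi'-b\Psi$. Primes on $\Psi$, $\theta$ and $\si\Psi''$ denote derivatives in $z$. Note that
\[
\theta'=\si\Psi'',\qquad z_t=-\frac\si\la,\qquad z_x=\frac1\la .
\]
Thus \eqref{mass} and \eqref{energy} give
\begin{equation}\label{dM}
\frac d{dt}\cM_{v,\la}=-\frac1\la\int\Psi''\,\mathcal Q+\frac1{\la^3}\int\Big(6\Psi^{(4)}e+(\si\Psi'')''\rho\Big),
\qquad \mathcal Q:=6k+\si(6e+j)+\si^2\rho .
\end{equation}
Set $g(s):=2f(s)+4F(s)/s$, which is of class $C^1$, and $G(s):=\int_0^sg$. Then
\[
\mathcal Q=\big(9u_{xx}^2+6\si u_x^2+\si^2u^2\big)+\si u\,g(u)+12f'(u)u_x^2+3f(u)^2 .
\]
With $r:=3u_{xx}-\si u$, one has the pointwise identities
\[
\begin{aligned}
9u_{xx}^2+6\si u_x^2+\si^2u^2&=r^2+3\si\,(u^2)_{xx},\\
\si u\,g(u)=(3u_{xx}-r)\,g(u)&=3G(u)_{xx}-3g'(u)u_x^2-r\,g(u).
\end{aligned}
\]
Consequently,
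\begin{equation}\label{Q}
\mathcal Q=\big(r^2-r\,g(u)+3f(u)^2\big)+3(4f'-g')(u)\,u_x^2+3\si\,(u^2)_{xx}+3G(u)_{xx}.
\end{equation}

The first condition in \eqref{H} gives $|g|\leq\frac{10}3|f|$ and $0\leq G\leq\frac{10}3F$. Since $\frac{19}{20}\cdot\frac{59}{20}>\frac{25}9$,
\[
r^2-r\,g(u)+3f(u)^2\geq\frac1{20}\big(r^2+f(u)^2\big).
\]
The second condition in \eqref{H} gives
\[
4f'(s)-g'(s)=\frac2{s^2}\Big(s^2f'(s)-2\big(sf(s)-F(s)\big)\Big)\geq0 .
\]
Finally, after two integrations by parts, the last two terms in \eqref{Q} contribute to \eqref{dM} the quantity
\[
-\frac3{\la^3}\int\Big((\si\Psi'')''u^2+\Psi^{(4)}G(u)\Big).
\]
This term and the last integral in \eqref{dM} are bounded by $C(1+|v|)\la^{-3}$, thanks to the conservation of \eqref{CL}.
\end{proof}

\begin{rem}\label{remTao}
For constant $\si$, \eqref{Q} shows that $\int\mathcal Q\,dx\geq0$. The discriminant of this quadratic polynomial in $\si$ is therefore nonpositive. This implies $\int e\int j\leq\int\rho\int k$, the inequality of \cite{Tao}.
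\end{rem}

\begin{cor}\label{macro}
Let $\la(t)=bt$ with $0<b\leq1$. For every $v\in\R$ and every $\Psi$ with $\Psi''\geq0$, the functional $\cM_{v,\la}(t)$ has a finite limit as $t\to+\infty$.
\end{cor}

\begin{proof}
It is bounded, and by \eqref{mono} it is nonincreasing up to an error that is integrable on $[1,\infty)$.
\end{proof}

\medskip
\noindent
\underline{Step 2:} A scale that shrinks and then expands.
\medskip

In this step $\Psi(z):=\log\cosh z$, so that $\Psi'=\tanh$ and $\Psi''=\sech^2$. Let $B_T:=[-T,T]^2$. The point of the next result is that its constant does not depend on $T$.

\begin{prop}\label{pinch}
Let $t_n\to+\infty$ and $v_n:=x_n/t_n\to v\in\R$, and set $u_n(t,x):=u(t_n+t,x_n+x)$. There is $C_0>0$ such that for all $T\geq1$,
\begin{equation}\label{box}
\limsup_{n\to\infty}\iint_{B_T}\Big[(3\partial_x^2u_n-vu_n)^2+f(u_n)^2\Big]dx\,dt\leq C_0 .
\end{equation}
\end{prop}

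\begin{proof}
In this proof the constants $C$ may depend on $v$, but not on $T$, $R$ or $n$. Fix $R\geq3T(2+|v|)$, and let $\la_*(t):=t/R$. Let $\la_n$ be the continuous function on $[t_n/2,2t_n]$ which is affine on each side of $t_n$ and satisfies
\[
\la_n(t_n/2)=\la_*(t_n/2),\qquad\la_n(t_n)=R,\qquad\la_n(2t_n)=\la_*(2t_n).
\]
Its slopes are $-\frac1R+\frac{2R}{t_n}$ and $\frac2R-\frac R{t_n}$. For $n$ large their absolute values lie in $[\frac1{2R},\frac2R]$. Hence $\la_n\geq R$ and
\[
\int_{t_n/2}^{2t_n}\frac{dt}{\la_n^3(t)}\leq\frac2R .
\]

We integrate \eqref{mono}, with parameters $(v_n,\la_n)$, on each of the two intervals. By \eqref{close}, we may replace $\cM$ by $\cV$ at the endpoints at a cost $C/R$. Since $\cV_{v_n,\la_n}$ is continuous at $t_n$, we obtain
\begin{equation}\label{drop}
\begin{aligned}
\frac1{20}\int_{t_n/2}^{2t_n}\frac1{\la_n}\int\sech^2(z)&\Big[(3u_{xx}-\si u)^2+f(u)^2\Big]dx\,dt\\
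&\leq\cV_{v_n,\la_*}(t_n/2)-\cV_{v_n,\la_*}(2t_n)+\frac CR .
\end{aligned}
\end{equation}
The function $\tanh$ is Lipschitz, so that
\[
|\cV_{v_n,\la_*}(t)-\cV_{v,\la_*}(t)|\leq CR\,|v_n-v|\qquad\text{for all }t>0 .
\]
Moreover, $\cV_{v,\la_*}$ is within $C/R$ of $\cM_{v,\la_*}$, which converges by Corollary \ref{macro}. Thus the upper limit of the right-hand side of \eqref{drop} is at most $C/R$.

Now suppose that $(t-t_n,x-x_n)\in B_T$ and that $n$ is large. Since $x-v_nt=(x-x_n)-v_n(t-t_n)$, the choice of $R$ gives
\[
|z|\leq\frac13,\qquad\la_n(t)\leq2R,\qquad|\si-v|\leq|v_n-v|+\frac1R\leq\frac1T .
\]
On this set, $\la_n^{-1}\sech^2(z)\geq\frac1{4R}$. Multiplying \eqref{drop} by $R$, we obtain \eqref{box} with $\si$ in place of $v$. Replacing $\si$ by $v$ changes the bound by at most a factor $2$ and an additive term $4M(u_0)/T$.
\end{proof}

\medskip
\noindent
\underline{Step 3:} Rigidity of solutions with finite flux.
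\medskip

\begin{lem}\label{rigid}
Let $v\in\R$, and let $w\in C(\R^2)$ be a distributional solution of \eqref{gKdV} with $\sup_t\|w(t)\|_{H^1}<\infty$. If $r:=3w_{xx}-vw$ and $f(w)$ belong to $L^2(\R^2)$, then $w\equiv0$.
\end{lem}

\begin{proof}
Here constants may depend on $w$ and $v$. By \eqref{mass}, $m:=M(w(t))$ is constant. Suppose that $m>0$. By hypothesis,
\[
a(t):=\|r(t)\|_{L^2}+\|f(w(t))\|_{L^2}\in L^2(\R).
\]

\emph{Case $v\geq0$.} We first check that $w$ conserves the energy. Denoting mollification in $x$ by a subscript $\de$,
\[
\frac d{dt}E(w_\de)=\int\big(\partial_x^2w_\de-f(w_\de)\big)\,\partial_x\big(f(w_\de)-f(w)_\de\big)\,dx .
\]
The first factor is bounded in $L^2_{\rm loc}(\R:L^2(\R))$, because $3w_{xx}=r+vw$. The second one tends to zero in that space as $\de\to0$. So $E(w(t))$ is constant. Using $3F(s)\leq sf(s)$, for almost every $t$,
\[
6E(w)+vm=-\int w\,r+6\int F(w)\leq2\sqrt m\;a(t).
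\]
Since $a\in L^2(\R)$, the left-hand side is nonpositive. Hence $E(w)=0$ and $w\equiv0$, a contradiction.

\medskip

\emph{Case $v<0$.} We show that the mass stays in a window of size $\sqrt T$ up to time $T$, and that this forces $r$ to be too large. The current of $w$ satisfies
\[
j+vw^2=\tfrac32(w^2)_{xx}-w\,r+2\big(wf(w)-F(w)\big).
\]
Therefore \eqref{mass} gives, for $T\geq1$,
\[
\Big|\frac d{dt}\int\chi\Big(\frac{x-vt}{\sqrt T}\Big)w^2\,dx\Big|\leq\frac{C\,a(t)}{T^{1/2}}+\frac C{T^{3/2}} .
\]
Because $a\in L^2$, we have $T^{-1/2}\int_0^Ta\to0$ as $T\to\infty$. Thus, for all large $T$,
\begin{equation}\label{window}
\int_{|x-vt|\leq2\sqrt T}w^2(t,x)\,dx\geq\frac m2,\qquad0\leq t\leq T .
\end{equation}
On the other hand, $w(t)\in H^2(\R)$ for almost every $t$, and $(3w_x^2+|v|w^2)_x=2w_xr$. Hence
\[
|v|\,\|w(t)\|_{L^\infty}^2\leq2\|w_x(t)\|_{L^2}\|r(t)\|_{L^2}\leq C\,a(t).
\]
With \eqref{window}, this gives $a(t)\geq c\,T^{-1/2}$ for almost every $t\in[0,T]$, where $c>0$ does not depend on $T$. Then $\int_{T/2}^Ta^2\geq c^2/2$ for all large $T$, which contradicts $a\in L^2(\R)$.
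\end{proof}

\medskip
\noindent
\underline{Step 4:} Conclusion.
\medskip

Suppose that \eqref{decay} fails. Then there are $t_n\to+\infty$, $x_n\in\R$ and $\eta>0$ with $|u(t_n,x_n)|\geq\eta$. By the $H^1$ bound, the mass of $u(t_n)$ in $(x_n-1,x_n+1)$ is bounded below. So \eqref{tail}, with $L=|x_n|/4$, shows that $x_n/t_n$ is bounded. Passing to a subsequence, we assume that $x_n/t_n\to v\in\R$.

The functions $u_n$ of Proposition \ref{pinch} are bounded in $L^\infty(\R:H^1)$, and $\partial_tu_n$ is bounded in $L^\infty(\R:H^{-2})$. By interpolation they are equicontinuous on $\R^2$. A subsequence therefore converges locally uniformly to a function $w$. This function solves \eqref{gKdV} in distributions, is bounded in $H^1$, and satisfies $|w(0,0)|\geq\eta$. By \eqref{box} and weak lower semicontinuity,
\[
\iint_{B_T}\Big[(3w_{xx}-vw)^2+f(w)^2\Big]\leq C_0\qquad\text{for all }T\geq1 .
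\]
Lemma \ref{rigid} gives $w\equiv0$, a contradiction. This proves \eqref{decay}.

\medskip

To prove \eqref{locH1}, let $t_n\to+\infty$ and $|x_n|\leq Nt_n$. We may assume that $x_n/t_n\to v$. Denote by $e_n$ and $k_n$ the energy density and current of $u_n$. By \eqref{decay}, $u_n\to0$ uniformly on each $B_T$. By \eqref{box}, $\partial_x^2u_n$ is bounded in $L^2(B_T)$, and an integration by parts gives $\partial_xu_n\to0$ in $L^2_{\rm loc}(\R^2)$. Therefore, for every $T\geq2$,
\[
\lim_{n\to\infty}\iint_{B_T}e_n=0,\qquad\limsup_{n\to\infty}\iint_{B_T}k_n\leq C_0 .
\]
Integrate \eqref{energy} with $\phi=\chi(2x/T)$ between the times $0$ and $t$, and average over $t\in[0,1]$. This yields
\[
\int_{|x|\leq T/2}e_n(0,x)\,dx\leq C\iint_{B_T}e_n+\frac CT\iint_{B_T}k_n .
\]
Hence $\limsup_n\int_{|x|\leq L}e_n(0,x)\,dx\leq CC_0/T$ for all large $T$. Letting $T\to\infty$ and using \eqref{decay}, we obtain \eqref{locH1}. \qed

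\section{Proof of Theorems \ref{TH2} and \ref{TH3}}\label{S3}

\begin{proof}[Proof of Theorem \ref{TH2}]
We take $v=0$ and $\la(t)=t$, so that $\si=z=x/t$. Integrating \eqref{mono} over $[1,\infty)$ with $\Psi=\log\cosh$ gives \eqref{prop}.

Now let $\Psi$ be bounded, with $\Psi'\in C_c^\infty(\R)$. The functional in \eqref{VM} is
\[
\cM(t)=\int6\Psi'(z)\,e-\int\big(\Psi-z\Psi'\big)(z)\,\rho .
\]
It is linear in $\Psi$, and $\Psi+K\log\cosh$ is convex for $K$ large. By Corollary \ref{macro}, $\cM(t)$ converges to some $\ell(\Psi)$. From \eqref{mass},
\[
\frac d{dt}\Big(t\int\Psi(z)\,\rho\Big)=-\cM(t)+\int\Psi'(z)\,(6e-j)+O(t^{-2}).
\]
Here $6e-j=8F(u)-2uf(u)$, which tends to zero in $L^1(\R)$ by \eqref{decay}. Integrating in time and dividing by $t$, we find
\[
\lim_{t\to+\infty}\int\Psi(z)\,\rho=-\ell(\Psi).
\]
By \eqref{tail}, the images of the measures $\rho(t)\,dx$ under $x\mapsto x/t$ are tight for $t\geq1$. They therefore converge, against bounded continuous functions, to a measure $\mu$ of total mass $M(u_0)$. In particular $\ell(\Psi)=-\int\Psi\,d\mu$.

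Given $\psi\in C_c^\infty(\R)$, choose $\Psi'=\psi$. Then
\[
\int6\psi(z)\,e=\cM(t)+\int\big(\Psi-z\psi\big)(z)\,\rho\ \longrightarrow\ -\int z\,\psi(z)\,d\mu(z).
\]
Since $e\geq0$ and $\int e=E(u_0)$, the measure $\mu$ is supported in $(-\infty,0]$ and $\int|z|\,d\mu\leq6E(u_0)$. Finally $\int F(u(t))\to0$, so \eqref{vel} holds for smooth $\psi$. The case $\psi\in C_c(\R)$ follows by density.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TH3}]
We use the following estimate from \cite{KPV2}, see also \cite[Lemma 2.1]{KKSV}. If $(\partial_t+\partial_x^3)U=\partial_xh_1+h_2$ on $[t_0,t_1]\times\R$, then
\begin{equation}\label{lin}
\|U\|_{L^\infty_tL^2_x}+\|U\|_{L^5_xL^{10}_t}\lesssim\|U(t_0)\|_{L^2}+\|h_1\|_{L^1_xL^2_t}+\|h_2\|_{L^1_tL^2_x}.
\end{equation}
Let $X(t_1):=\|u\|_{L^5_xL^{10}_t}+\|u_x\|_{L^5_xL^{10}_t}$, with norms taken on $[t_0,t_1]\times\R$. By \eqref{lin} and Proposition \ref{Cauchy}, $X$ is finite and continuous, and $X(t_0)=0$.

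Given $\eta>0$, Theorem \ref{TH1} provides $t_0$ such that $|f(u)|\leq\eta|u|^5$ and $|f'(u)|\leq\eta u^4$ for $t\geq t_0$. By H\"older's inequality,
\[
\|f(u)\|_{L^1_xL^2_t}+\|f(u)_x\|_{L^1_xL^2_t}\leq\eta\,X(t_1)^5 .
\]
Applying \eqref{lin} to $u$ and $u_x$ gives $X\leq C+C\eta X^5$. For $\eta$ small, a continuity argument shows that $X$ is bounded on $[t_0,\infty)$. Thus $f(u)$ and $f(u)_x$ belong to $L^1_xL^2_t([t_0,\infty)\times\R)$. By \eqref{lin} applied to the Duhamel term, $e^{t\partial_x^3}u(t)$ is Cauchy in $H^1$ as $t\to+\infty$.
\end{proof}

\end{document}
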